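\documentclass{amsart}
\usepackage{amssymb, amsmath}
\renewcommand{\baselinestretch}{1.1}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\z}{{\mathbb Z}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Quaternary forms of discriminant $p^2$]{Integers less than $p^2$ represented by quaternary forms of discriminant $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a large prime. By Deligne's bound, a positive definite quaternary quadratic form of discriminant $p^2$ represents every integer $n\ge p^{2+\eps}$ not divisible by $p$. We prove that for each $n\ge p^{2-\delta}$ not divisible by $p$, where $\delta=10^{-7}$, the expected asymptotic formula for the number of representations holds for all but $O(p^{9/10})$ of the roughly $p^2$ classes of such forms. In particular, every supersingular $\ell$-isogeny graph in characteristic $p$ has radius at most $(2-\delta)\log_\ell p+1$, which is below the bound given by the Ramanujan property.
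\end{abstract}

\maketitle

\section{Introduction}

Jacobi made Lagrange's four square theorem exact by expressing the number of representations as a divisor sum. For a general positive definite quaternary form, a Fourier coefficient of a cusp form has to be added to such a sum. Since the work of Kloosterman \cite{kl}, a central problem has been to decide from which point on the divisor sum dominates. Explicit answers were given by Schulze-Pillot \cite{sp}, Hanke \cite{ha} and Rouse \cite{ro}, all based on Deligne's bound for Hecke eigenvalues. The same bound enters the theorem of Kim and Oh \cite{ko} that, for a prime $p\ge7$, every positive integer is a sum of at most four squares prime to $p$.

The forms of discriminant $p^2$ are the natural family on which to test whether one can do better. For $p=2$ there is only the norm form of the Hurwitz quaternions, which gives Jacobi's formula. For large $p$ there are $\asymp p^2$ classes, and each such form $f$ satisfies
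\begin{equation}\label{deligne}
r(n,f)=\frac{24\,\sigma(n)}{p-1}+O\big(\tau(n)\sqrt n\big)\qquad (p\nmid n).
\end{equation}
Here $\sigma(n)$ and $\tau(n)$ are the sum and the number of the divisors of $n$. This is an asymptotic formula for $n\ge p^{2+\eps}$, and it gives no lower bound for $n\le p^{2-\eps}$.

These forms are the degree forms on the lattices of isogenies between supersingular elliptic curves. The case $n=\ell^k$ of \eqref{deligne} therefore shows that the supersingular $\ell$-isogeny graph, which is a Ramanujan graph by Pizer \cite{piz}, has diameter at most $(2+o(1))\log_\ell p$. Steiner \cite{st} reached the same bound without the Ramanujan property. Almost all pairs of vertices of a Ramanujan graph are much closer, as was shown by Lubetzky and Peres \cite{lp} and Sardari \cite{sa}, and the experiments in \cite{adv} suggest that the true constant is $1$. To our knowledge, the constant $2$ has not been lowered even for the radius, that is, for the largest distance from a single well chosen vertex. At $n=p^{2-\delta}$, the mean square argument behind the results on almost all pairs allows $p^{1+\delta+\eps}$ exceptional pairs, which is more than the number of vertices.

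In this article, we prove that for $0<\eta\le 1/8$, $\delta=\eta/200000$, and any integer $n\ge p^{2-\delta}$ not divisible by $p$, the formula
$$
r(n,f)=\frac{24\,\sigma(n)}{p-1}\big(1+O(p^{-\delta})\big)
$$
holds for all but $O(p^{7/8+\eta})$ classes of forms $f$ of discriminant $p^2$ (Theorem \ref{main}). It follows that almost every vertex of the isogeny graph lies within distance
$$
(2-10^{-7})\log_\ell p+1
$$
of \emph{every} other vertex (Corollary \ref{radius}). We do not prove that the exceptional set is empty, so the question for the diameter remains open. We have not tried to optimize $\delta$.

The idea is as follows. Many exceptional pairs would give a partial matching $x\mapsto y$ of the supersingular curves that correlates with a Hecke operator. Since the Hecke operators commute, the matching must often preserve the degrees of isogenies. So two forms $f_{xx'}$ and $f_{yy'}$ often share many of their values slightly above $\sqrt p$. In this range the variables are tiny compared with the coefficients, and the common values force a rational isometry of small height. Hence $x$ and $y$ are joined, up to Frobenius, by an isogeny of small degree. Such pairs are treated separately.

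The amplification that we use goes back to Duke, Friedlander and Iwaniec \cite{dfi}. Bounding diagonal matrix coefficients by the Hilbert--Schmidt norm of a Hecke average follows the approach to quantum ergodicity of Brooks, Le Masson and Lindenstrauss \cite{bll}. Rational spaces of quadratic forms cut out by linear conditions of small height were used by Blomer and Maga \cite{bm} in the sup-norm problem.

A \emph{form} will always be $f(u)=\frac12u^tM_fu$, where $M_f$ is a positive definite symmetric $4\times4$ integral matrix with even diagonal. Its discriminant is $\det M_f$, and $r(n,f)$ is the number of $u\in\z^4$ with $f(u)=n$. If $f$ is Minkowski reduced and $\mu_1\le\dots\le\mu_4$ are its diagonal coefficients, then $\mu_1$ is its minimum, the entries of $M_f$ are $O(\mu_4)$, and
\begin{equation}\label{mink}
f(u)\asymp\sum_i\mu_iu_i^2,\qquad \mu_1\mu_2\mu_3\mu_4\asymp\det M_f.
\end{equation}

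Let $X$ be the set of isomorphism classes of supersingular elliptic curves over $\overline{\mathbb F}_p$. For $x\in X$, let $E_x$ be a representative, let $\bar x$ be the class of its Frobenius conjugate, and put $w_x=|\Aut E_x|/2$. For $p\ge5$ we have $w_x\le3$ and $V:=\sum_x1/w_x=(p-1)/12$. We write $f_{xy}$ for the degree form on $\Hom(E_x,E_y)$ in a fixed reduced basis, and put $r_{xy}(n)=r(n,f_{xy})$. By Deuring's correspondence, the $f_{xy}$ are the normalized norm forms of the ideals of maximal orders in the quaternion algebra $B$ ramified at $p$ and $\infty$. Up to isometry, these are exactly the forms of discriminant $p^2$. We say that $x$ is \emph{$Y$-close} to $y$ if there is an isogeny of degree at most $Y$ from $E_x$ to $E_y$ or to $E_{\bar y}$. This relation is symmetric, and each $x$ is $Y$-close to $O(Y^2)$ classes.

The prime $p$ is assumed to be large in terms of $\eta$. The letter $\eps$ denotes an arbitrarily small positive number, not always the same, and implied constants depend at most on $\eps$ and $\eta$. For the facts on quaternion orders, their norm forms and supersingular curves, we refer to \cite{gr}, \cite{po} and \cite[Chapters 41, 42]{vo}.

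\section{Quadratic forms with many common values}

We use two bounds for the number of integral points in $[-N,N]^n$ on an irreducible variety in $\mathbb A^n$ over $\overline\q$ of dimension $m$ and degree $d$. This number is always $O(N^m)$. By a theorem of Pila \cite{pi}, it is
\begin{equation}\label{pila}
O(N^{m-1/2+\eps})\qquad\text{if } d\ge2.
\end{equation}
The constants depend only on $n$, $d$ and $\eps$. (If the variety is not defined over $\q$, then \eqref{pila} follows from the first bound by intersecting with a conjugate.)

We call a form $f$ \emph{$A$-special} if $M_f$ is a rational linear combination of five symmetric integral matrices whose entries are at most $A$ in absolute value.

\begin{lem}\label{special}
Let $1\le A\le p^{1/5}$ and $N\ge1$. The number of $A$-special forms $f$ of discriminant $p^2$ such that the entries of $M_f$ lie in $[-N,N]$ is $O(A^{50}N^{7/2+\eps})$.
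\end{lem}

\begin{proof}
There are $O(A^{50})$ choices of the five matrices $F_1,\dots,F_5$. Fix one, and assume that their span $\mathcal U$ over $\q$ contains a matrix of determinant $p^2$. Take $\dim\mathcal U$ suitable matrix entries as coordinates on $\mathcal U$. The matrices to be counted give distinct integral points of size at most $N$ on the hypersurface $\det=p^2$. If $\dim\mathcal U\le4$, there are $O(N^3)$ of them. If $\dim\mathcal U=5$, then by \eqref{pila} it suffices to show that the hypersurface contains no hyperplane.

Suppose that it contains one. The hyperplane misses the origin, so by homogeneity $G(s)=\det(\sum s_iF_i)$ is the fourth power of a linear form over $\overline\q$. Since $G$ has integral coefficients of size $O(A^4)$, Gauss's lemma gives $G=c\,l^4$, where $l$ is a primitive integral linear form and $c$ is an integer with $0<|c|<p$. Then $p^2/c$ is the fourth power of a rational number. This is impossible, as its $p$-adic order is $2$.
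\end{proof}

\begin{lem}\label{jacobian}
Let $\mathcal U$ be a space of rational symmetric $4\times4$ matrices that has dimension at least $6$ and contains a nonsingular matrix. Then there are $F_1,\dots,F_4\in\mathcal U$ such that the polynomial $\det(F_1u,F_2u,F_3u,F_4u)$ in $u$ is not zero.
\end{lem}

\begin{proof}
Let $\mathcal R\subset\Sym^2\cc^4$ be the annihilator of $\mathcal U$ under the pairing $(F,uv)\mapsto u^tFv$. Then $\dim\mathcal R\le4$. If the lemma fails, then for every $u\in\cc^4$ there is a $v\ne0$ with $uv\in\mathcal R$. So the projective variety $\{([u],[v]):uv\in\mathcal R\}$ has dimension at least $3$. By unique factorization, its map to $\mathbb P(\mathcal R)$ has finite fibres. Hence $\dim\mathcal R=4$, and every element of $\mathcal R$ is a product, that is, has rank at most $2$.

There is an element $ab\in\mathcal R$ with $a,b$ independent, because the difference of two non-proportional squares is of this kind. Put $P=\cc a+\cc b$, and let $uv\in\mathcal R$ with $u\notin P$. If $v\notin P+\cc u$, then $ab+uv$ has rank $4$. If $v\in P+cu$ with $c\ne0$, then $ab+t\,uv$ has rank $3$ for small $t\ne0$. Therefore $v=\alpha a+\beta b$ for some $\alpha,\beta\in\cc$, and the identity
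$$
ab+uv=(a+\beta u)(b+\alpha u)-\alpha\beta u^2
$$
shows that $\alpha\beta=0$. Thus $\mathcal R$ lies in the union of the subspaces $a\cc^4$, $b\cc^4$ and $\Sym^2P$, and hence in one of them. Comparing dimensions, we may assume that $\mathcal R=a\cc^4$. Then $Fa=0$ for all $F\in\mathcal U$, which is a contradiction.
\end{proof}

\begin{prop}\label{rigid}
Let $R$ be sufficiently large, and let $f$ and $f'$ be forms that are not $R^{39}$-special. Let $S$ be a set of pairs $(u,u')$ of vectors in $\z^4\cap[-R,R]^4$ with $f(u)=f'(u')$. Assume that no vector occurs more than twice as a first component, or more than twice as a second component. Then one of the following holds:
\begin{itemize}
\item[(i)] $|S|\ll R^{7/2+\eps}$;
\item[(ii)] there are a rational matrix $\gamma$ and a positive integer $d\le24R^4$ such that $d\gamma$ is integral and $f'(\gamma u)=f(u)$ for all $u$.
\end{itemize}
\end{prop}

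\begin{proof}
Let $\mathcal W$ be the space of pairs $(F,F')$ of rational symmetric matrices such that
\begin{equation}\label{system}
u^tFu=u'^tF'u'
\end{equation}
for all $(u,u')\in S$. This subspace of $\q^{20}$ contains $(M_f,M_{f'})$, and it is defined by linear equations with integral coefficients of size $O(R^2)$. By Cramer's rule, it has an integral basis with entries $O(R^{38})$. Since $f$ and $f'$ are not $R^{39}$-special, both projections of $\mathcal W$ have dimension at least $6$. Let $J(u)$ and $J'(u')$ be the nonzero quartic polynomials that Lemma \ref{jacobian} gives for the two projections. Only $O(R^3)$ elements of $S$ satisfy $J(u)J'(u')=0$.

Now let $\mathcal Z\subset\mathbb A^8$ be the set of all $(u,u')$ satisfying \eqref{system} for every $(F,F')\in\mathcal W$. It contains $S$ and is defined by at most $20$ quadrics, so the number and the degrees of its irreducible components are bounded. A tangent vector $(\xi,\xi')$ to $\mathcal Z$ at $(u,u')$ satisfies $\xi^tFu=\xi'^tF'u'$ for all $(F,F')\in\mathcal W$. If $J(u)J'(u')\ne0$, it follows that $\xi=0$ if and only if $\xi'=0$. Hence a component through such a point has dimension at most $4$. Moreover, if it is linear of dimension $4$, then it is the graph of an affine map $u'=\gamma u+b$.

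Assume that (i) fails. By \eqref{pila}, one of these graphs contains at least $R^{7/2}$ points of $S$. Their first components are distinct, and so they do not lie in an affine hyperplane. Hence $\gamma$ and $b$ are rational. The graph lies in $\mathcal Z$, so $f'(\gamma u+b)=f(u)$ identically. Taking $u=0$ gives $b=0$. Finally, choose four points of $S$ on the graph whose first components $u_1,\dots,u_4$ are independent. Then (ii) holds with $d=|\det(u_1,\dots,u_4)|$.
\end{proof}

\begin{lem}\label{close}
Let $x,x',y,y'\in X$. Assume that $f_{yy'}(\gamma u)=f_{xx'}(u)$ for all $u$, where $d\gamma$ is an integral matrix and $d$ is a positive integer. Then, after interchanging $x$ and $x'$ if necessary, $y$ is $d^8$-close to $x$ and $y'$ is $d^8$-close to $x'$. In particular, each class of forms contains $f_{xx'}$ for at most $8$ pairs $(x,x')$.
\end{lem}

\begin{proof}
Composition with a fixed isogeny $E_{x'}\to E_x$ identifies $\Hom(E_x,E_{x'})$ with a lattice $L\subset B$, and the degree with a multiple of the reduced norm. The right and left orders of $L$ are isomorphic to $\End E_x$ and $\End E_{x'}$. Define $L'\subset B$ in the same way for $(y,y')$. Then $\gamma$ becomes a similitude of $(B,\nrd)$, so it is of the form $u\mapsto aub$ or $u\mapsto a\bar ub$ with $a,b\in B^\times$. In the second case we interchange $x$ and $x'$. The right and left orders of $L''=\gamma L$ are then isomorphic to $\End E_x$ and $\End E_{x'}$.

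The two forms have the same discriminant, so $dL''$ has index $d^4$ in $L'$. Hence $d^3L'\subset L''$. Let $O'$ and $O''$ be the right orders of $L'$ and $L''$. From $d^4L'O''\subset dL''\subset L'$ we obtain $d^4O''\subset O'$. Thus $I=d^4O'O''$ is a left ideal of $O'\simeq\End E_y$ that contains $d^4$ and has right order $O''$. It defines an isogeny of degree $\nrd I\le d^8$ from $E_y$ to a curve whose endomorphism ring is isomorphic to $O''\simeq\End E_x$. By Deuring's theorem, that curve is isomorphic to $E_x$ or $E_{\bar x}$. The same argument for the conjugate lattices gives the assertion on $y'$. The last statement is the case $d=1$.
\end{proof}

\section{Sums of Hecke eigenvalues}

We recall Eichler's theory of Brandt matrices (see \cite{gr}). Give the real functions on $X$ the inner product $\langle\varphi,\psi\rangle=\sum_x\varphi(x)\psi(x)/w_x$, and put
$$
(T_n\varphi)(x)=\sum_y\frac{r_{xy}(n)}{2w_y}\varphi(y).
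$$
These operators are self-adjoint, and $T_mT_n=\sum_{d\mid(m,n)}d\,T_{mn/d^2}$ if $p\nmid mn$. There is an orthonormal basis $\varphi_0=V^{-1/2},\varphi_1,\dots,\varphi_{|X|-1}$ with $T_n\varphi_j=\sqrt n\,\lambda_j(n)\varphi_j$. For $p\nmid n$ we have $\lambda_0(n)=\sigma(n)/\sqrt n$, so that
\begin{equation}\label{spectral}
\frac{r_{xy}(n)}2=\frac{\sigma(n)}V+\sqrt n\sum_{j\ge1}\lambda_j(n)\varphi_j(x)\varphi_j(y).
\end{equation}
For $j\ge1$, the $\lambda_j(n)$ are the normalized eigenvalues of the newforms of weight $2$ on $\Gamma_0(p)$, and $|\lambda_j(n)|\le\tau(n)$. We also have $\varphi_j(\bar x)=\kappa_j\varphi_j(x)$ with $\kappa_j=\sqrt p\,\lambda_j(p)=\pm1$. Since $\sum_j\varphi_j(x)^2=w_x\le3$, the estimate \eqref{deligne} follows from \eqref{spectral}.

Eichler's trace formula \cite[Proposition 1.9]{gr} reads $\tr T_n=\sum_{s^2\le4n}H_p(4n-s^2)$. Here $H_p(0)=V/2$, and for $D>0$ the number $H_p(D)$ lies between $0$ and the Hurwitz class number of $-D$, which is $O(D^{1/2+\eps})$. Hence
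\begin{equation}\label{trace}
\tr T_{k^2}=V+O(k^{2+\eps})\qquad(p\nmid k).
\end{equation}

\begin{lem}\label{moments}
\begin{itemize}
\item[(i)] If $p\nmid k$, then $\sum_{x,y\in X}r_{xy}(k)(r_{xy}(k)-2)\ll k^{2+\eps}$.
\item[(ii)] If $Z\subset X$ has $W$ elements and $1\le T<p$, then
$$
\sum_{x,x'\in Z}\ \sum_{1\le k\le T}r_{xx'}(k)\ll p^\eps\left(\frac{T^2W^2}p+T^{3/2}W\right).
$$
\end{itemize}
\end{lem}

\begin{proof}
By the Hecke relations and \eqref{trace},
$$
\sum_{x,y}\frac{r_{xy}(k)^2}{4w_xw_y}=\tr T_k^2=V\sigma(k)+O(k^{2+\eps}),\qquad
\sum_{x,y}\frac{r_{xy}(k)}{2w_xw_y}=V\sigma(k).
$$
As $r_{xy}(k)$ is even, the terms in (i) are non-negative, and (i) follows by subtraction. For (ii), sum over $k$ the bound $\langle T_k1_Z,1_Z\rangle\le\sigma(k)W^2/V+\tau(k)\sqrt k\,W$.
\end{proof}

For a real function $\Phi$ on $X\times X$, we define
\begin{align*}
c_{ij}(\Phi)&=\sum_{x,y}\frac{\Phi(x,y)\varphi_i(x)\varphi_j(y)}{w_xw_y},\\
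S_k(\Phi)&=\sum_{x,y,x',y'}\frac{\Phi(x,y)\Phi(x',y')\,r_{xx'}(k)\,r_{yy'}(k)}{4w_xw_yw_{x'}w_{y'}}.
\end{align*}
By \eqref{spectral}, we have $S_k(\Phi)=k\sum_{i,j\ge0}\lambda_i(k)\lambda_j(k)c_{ij}(\Phi)^2$ for $p\nmid k$.

\begin{lem}\label{amplify}
Let $p^{1/4}\le K\le p^{1/3}$. Assume that every row sum and every column sum of $|\Phi|$ is at most $1$. Then
$$
\sum_{j\ge1}|c_{jj}(\Phi)|\ll p^{7/8+\eps}+\frac{p^{1/2+\eps}}{K^2}\Big(\sum_{q\ne q'}|S_{qq'}(\Phi)|\Big)^{1/2},
$$
where $q$ and $q'$ run over the primes in $(K,2K]$.
\end{lem}

\begin{proof}
By Schur's test, the matrix $(c_{ij})$ has operator norm at most $1$. So each of its rows and columns has Euclidean length at most $1$. Let $P\asymp K/\log K$ be the number of primes $q$. Call $j\ge1$ \emph{good} if $\sum_q\lambda_j(q)^2\ge P/2$. Since $\lambda_j(q)^2=1+\lambda_j(q^2)$, every other $j\ge1$ satisfies $|\sum_q\lambda_j(q^2)|>P/2$. By \eqref{trace}, we have $\sum_{j\ge1}\lambda_j(k^2)\ll p/k+k^{1+\eps}$. Using this with $k=qq'$, we obtain
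$$
\sum_{j\ge1}\Big(\sum_q\lambda_j(q^2)\Big)^2\ll Pp+P^2\big(pK^{-2}+K^{2+\eps}\big).
$$
So $O(p^{3/4+\eps})$ indices are not good, and they contribute $O(p^{3/4+\eps})$ to $\sum|c_{jj}|$.

For the good indices, positivity gives
\begin{align*}
\frac{P^2}4\sum_{j\text{ good}}c_{jj}^2&\le\sum_{i,j\ge0}\Big(\sum_q\lambda_i(q)\lambda_j(q)\Big)^2c_{ij}^2\\
&=\sum_q\sum_{i,j\ge0}\lambda_i(q)^2\lambda_j(q)^2c_{ij}^2+\sum_{q\ne q'}\frac{S_{qq'}(\Phi)}{qq'}.
\end{align*}
For each $q$ in the first sum, the terms with $i,j\ge1$ give $O(p)$, those with exactly one index $0$ give $O(q)$, and the term $i=j=0$ gives $O(q^2)$. So the first sum is $O(Pp)$. The lemma now follows from Cauchy's inequality, since $pK^{-1/2}\le p^{7/8}$.
\end{proof}

The next lemma is a standard application of Petersson's formula, with the harmonic weights removed in the manner of Kowalski and Michel \cite{km}.

\begin{lem}\label{petersson}
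Let $a$ be an integer not divisible by $p$ with $p\le a\le p^{5/2}$. Then
$$
\sum_{j\ge1}\kappa_j^\nu\lambda_j(a)\ll p^{49/50+\eps}\qquad\text{for }\nu=0,1.
$$
\end{lem}

\begin{proof}
Let $L_j(s)=(1-p^{-2s})\zeta(2s)\sum_k\lambda_j(k^2)k^{-s}$ be the symmetric square $L$-function, which is entire, and put $h_j=2\pi^2/(pL_j(1))$. We have $h_j\ll p^{-1+\eps}$ by \cite{hl}. Petersson's formula (see \cite[Section 2]{ils}) states that for $b>1$,
$$
\sum_{j\ge1}h_j\lambda_j(b)=-2\pi\sum_{c\ge1}\frac{S(b,1;pc)}{pc}J_1\Big(\frac{4\pi\sqrt b}{pc}\Big),
$$
where $S(b,1;pc)$ is the Kloosterman sum. Let $p\nmid b$ and $1<b\le p^{13/5}$. By Weil's bound and $J_1(t)\ll\min(1,t)$, the right side is $O(b^{1/4}p^{-1+\eps})$. Next we replace $b$ by $pb$. The sum $S(pb,1;pc)$ vanishes if $p\mid c$, and otherwise its absolute value is at most $\tau(c)\sqrt c$. So the right side becomes $O(b^{1/4}p^{-5/4+\eps})$. Since $\kappa_j\lambda_j(b)=\sqrt p\,\lambda_j(pb)$, we conclude that
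\begin{equation}\label{harmonic}
\sum_{j\ge1}h_j\kappa_j^\nu\lambda_j(b)\ll p^{-1/10+\eps}.
\end{equation}

Put $D=p^{1/25}$. A shift of contour gives
$$
L_j(1)=\sum_{k\ge1}\sum_{p\nmid d}\frac{\lambda_j(k^2)}{d^2k}e^{-d^2k/D}-\frac1{2\pi i}\int_{(-1/2)}L_j(1+s)\Gamma(s)D^s\,ds.
$$
Multiply this by $ph_j\kappa_j^\nu\lambda_j(a)/2\pi^2$ and sum over $j\ge1$. The left side becomes the sum to be estimated. The terms with $k>p^{1/20}$ are negligible. For the other terms, we write $\lambda_j(a)\lambda_j(k^2)=\sum_{t\mid(a,k^2)}\lambda_j(ak^2/t^2)$ and apply \eqref{harmonic}. They contribute $O(p^{9/10+\eps})$. Finally, Iwaniec and Michel \cite[Theorem 1.1]{im} proved that $\sum_j|L_j(s)|^2\ll|s|^Cp^{1+\eps}$ on the line $\mathrm{Re}\,s=1/2$, with an absolute constant $C$. Hence the integrals contribute $O(p^{1+\eps}D^{-1/2})$.
\end{proof}

\section{When $x$ is not close to $y$}

In this section and the next, we fix $0<\eta\le1/8$ and put
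$$
H=p^{\eta/2000},\qquad K=p^{1/4}H,\qquad M=4K^2=4\sqrt p\,H^2,\qquad R=H^{9/8}.
$$
From now on, \emph{close} means $H^{37}$-close. A subset of $X\times X$ is a \emph{matching} if both projections are injective on it. We call a pair $(x,x')$ \emph{regular} if
\begin{enumerate}
\item the minimum of $f_{xx'}$ is greater than $\sqrt p\,H^{-1/5}$;
\item $r_{xx'}(k)\le2$ for all $k\le M$;
\item $f_{xx'}$ is not $H^{44}$-special.
\end{enumerate}
If (1) holds, then \eqref{mink} shows that the entries of the matrix of $f_{xx'}$ are at most $\sqrt p\,H$ in absolute value. It also shows that a vector $u$ with $f_{xx'}(u)\le M$ has coordinates $O(H^{11/10})$, and so lies in $[-R,R]^4$. Sums over $k\le M$ below are over positive integers.

\begin{lem}\label{irregular}
Let $Z\subset X$ have $W\ge p^{7/8}H^{1200}$ elements. Then
$$
\sum_{x,x'\in Z}\ \sum_{k\le M}r_{xx'}(k)^2\ll p^\eps W^2H^4,
$$
and the pairs that are not regular contribute $O(p^\eps W^2H^{18/5})$ to this sum.
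\end{lem}

\begin{proof}
Write $r^2=2r+r(r-2)$. By Lemma \ref{moments}(i), the terms $r(r-2)$ contribute $O(M^{3+\eps})=O(W^2)$. So it suffices to prove both bounds with $r_{xx'}(k)$ in place of its square. The first one is then Lemma \ref{moments}(ii).

Consider the pairs for which the minimum lies in $(T/2,T]$, where $1\le T\le\sqrt p\,H^{-1/5}$. By \eqref{mink}, each of them satisfies
$$
\sum_{k\le M}r_{xx'}(k)\ll\prod_{i=1}^4\Big(1+\sqrt{M/\mu_i}\Big)\ll (M/T)^{3/2}+M^2/p,
$$
as one sees by separating the cases $\mu_4>M$ and $\mu_4\le M$. The number of these pairs is bounded by Lemma \ref{moments}(ii). So their contribution is
$$
\ll p^\eps\Big(\frac{T^2W^2}p+T^{3/2}W\Big)\Big(\frac{M^{3/2}}{T^{3/2}}+H^4\Big)\ll p^\eps\big(W^2H^{18/5}+p^{3/4}WH^4\big).
$$
Summing over dyadic values of $T$ disposes of the pairs that violate (1).

Every remaining pair contributes $O(R^4)$. By Lemma \ref{moments}(i), only $O(M^{3+\eps})$ of them violate (2). By Lemmas \ref{special} and \ref{close}, only $O(p^{7/4+\eps}H^{2204})$ of them violate (3). Together they contribute $O(p^\eps W^2)$.
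\end{proof}

\begin{prop}\label{common}
Let $\Omega$ be a matching of $W\ge p^{7/8}H^{1200}$ pairs $(x,y)$, in each of which $x$ is not close to $y$. Then
$$
\sum_{(x,y),(x',y')\in\Omega}\ \sum_{k\le M}r_{xx'}(k)\,r_{yy'}(k)\ll p^\eps W^2H^{63/16}.
$$
\end{prop}

\begin{proof}
Since $\Omega$ is a matching, a term of the outer sum is determined by $(x,x')$, and also by $(y,y')$. Apply Lemma \ref{irregular} to the two projections of $\Omega$. By Cauchy's inequality, the terms in which $(x,x')$ or $(y,y')$ is not regular contribute $O(p^\eps W^2H^{19/5})$.

Assume that both pairs are regular. The inner sum is the cardinality of
$$
S=\{(u,u')\in\z^4\times\z^4:0<f_{xx'}(u)=f_{yy'}(u')\le M\}.
$$
Since $R^{39}\le H^{44}$, Proposition \ref{rigid} applies to $S$. In case (i), we have $|S|\ll p^\eps H^{63/16}$, as required. In case (ii), we have $d^8\le H^{37}$, so $y$ is close to $x$ or to $x'$ by Lemma \ref{close}. The first possibility is excluded by hypothesis. The second occurs for $O(WH^{74})$ terms, each of size $O(R^4)$, and these contribute $O(W^2)$.
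\end{proof}

The following theorem holds for every operator of norm at most $1$ in the cuspidal Hecke algebra.

\begin{thm}\label{far}
Let $a_j$ be real numbers with $|a_j|\le1$, and let
$$
U(x,y)=\sum_{j\ge1}a_j\varphi_j(x)\varphi_j(y).
$$
The number of pairs $(x,y)$ such that $x$ is not close to $y$ and $|U(x,y)|>H^{-1/40}$ is $O(p^{7/8+\eta})$.
\end{thm}

\begin{proof}
Let $\mathcal E$ be the set of these pairs. For each $x$, we have
$$
\sum_yU(x,y)^2/w_y=\sum_{j\ge1}a_j^2\varphi_j(x)^2\le3.
$$
So each row and each column of $\mathcal E$ has $O(H^{1/20})$ elements. Let $\Omega$ be a maximal matching in $\mathcal E$ and put $W=|\Omega|$. Then $|\mathcal E|\ll WH^{1/20}$, and it suffices to show that $W<p^{7/8}H^{1200}$.

Suppose not. Let $\Phi$ be the sign of $U$ on $\Omega$, and $0$ elsewhere. Then
$$
\sum_{j\ge1}a_jc_{jj}(\Phi)=\sum_{(x,y)\in\Omega}\frac{|U(x,y)|}{w_xw_y}\ge\frac19WH^{-1/40}.
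$$
On the other hand, Proposition \ref{common} gives $\sum_{q\ne q'}|S_{qq'}(\Phi)|\ll p^\eps W^2H^{63/16}$. Since $K^2=\sqrt p\,H^2$, Lemma \ref{amplify} implies that
$$
WH^{-1/40}\ll p^{7/8+\eps}+p^\eps WH^{-1/32}.
$$
If $\eps$ is small enough in terms of $\eta$, this is false for large $p$.
\end{proof}

\section{When $x$ is close to $y$}

The choice $a_j=1$ shows that Theorem \ref{far} does not extend to close pairs. For these we use Lemma \ref{petersson}, which says that $T_n$ does not correlate with the Hecke operators of small index.

For a positive integer $m\le H^{37}$, let $X_m$ be the set of isomorphism classes of pairs $e=(E,C)$, where $E$ is a supersingular curve and $C\subset E$ is a cyclic subgroup of order $m$. Let $x(e)$ and $y(e)$ be the classes of $E$ and $E/C$, and put $w_e=|\Aut(E,C)|/2$. We take $E=E_{x(e)}$ and fix an isogeny $\alpha_e:E_{x(e)}\to E_{y(e)}$ with kernel $C$. For a function $\varphi$ on $X$, counting the orbits of $\Aut E_x$ gives
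\begin{equation}\label{fibre}
\sum_{x(e)=x}\frac{\varphi(y(e))}{w_e}=\frac1{w_x}\sum_C\varphi(E_x/C)=\frac1{w_x}\sum_{d^2\mid m}\mu(d)(T_{m/d^2}\varphi)(x).
\end{equation}
Here $\mu$ is the M\"obius function, and $C$ runs over the $\psi(m)=m\prod_{q\mid m}(1+1/q)$ cyclic subgroups of order $m$. Means and inner products on $X_m$ are taken with the weights $1/w_e$, whose sum is $\psi(m)V$.

For $k$ prime to $pm$ and $e'=(E',C')$, let $r_{ee'}(k)$ be the number of isogenies $u:E\to E'$ of degree $k$ with $u(C)=C'$. The Hecke operators on $X_m$ are given by $(T_kg)(e)=\sum_{e'}r_{ee'}(k)g(e')/(2w_{e'})$. They are self-adjoint and multiplicative in $k$. For a prime $q\nmid pm$, the operator $T_q$ has norm at most $2\sqrt q$ on the functions of mean zero (see \cite{piz}, \cite[Section 3]{ba} or \cite{cl}).

\begin{lem}\label{variance}
Let $g$ be a real function on $X_m$ with mean zero and $|g|\le2$. Then
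$$
\sum_{j\ge1}\Big|\sum_{e\in X_m}\frac{g(e)}{w_e}\varphi_j(x(e))\varphi_j(y(e))\Big|\ll\psi(m)\,p^{7/8+\eps}.
$$
\end{lem}

\begin{proof}
Define
$$
\Phi(x,y)=\frac{w_xw_y}{6\psi(m)}\sum_{x(e)=x,\ y(e)=y}\frac{g(e)}{w_e}.
$$
By \eqref{fibre}, the row sums of $|\Phi|$ are at most $1$. Passing to dual isogenies gives the same bound for the column sums. The sum in the lemma equals $6\psi(m)\sum_{j\ge1}|c_{jj}(\Phi)|$.

Let $k=qq'$ be as in Lemma \ref{amplify}. It is prime to $m$, because $m<K$. We have
$$
36\psi(m)^2S_k(\Phi)=\sum_{e,e'}\ \sum_{u,v}\frac{g(e)g(e')}{4w_ew_{e'}},
$$
where $u:E_{x(e)}\to E_{x(e')}$ and $v:E_{y(e)}\to E_{y(e')}$ run over the isogenies of degree $k$. If $v\alpha_e=\pm\alpha_{e'}u$, then $u(C)=C'$. Conversely, for each $u$ with $u(C)=C'$, there are exactly two such $v$. So these terms add up to $\langle T_kg,g\rangle$, which is $O(\sqrt k\,\psi(m)p)$.

To each of the other terms we attach the pair $(v\alpha_e,\alpha_{e'}u)$. It consists of two isogenies of degree $km$ from $E_{x(e)}$ to $E_{y(e')}$ that are not equal up to sign. By Lemma \ref{moments}(i), there are $O((km)^{2+\eps})$ such pairs in all. The $m$-part of the kernel of the first isogeny determines $e$, and then $v$. The $k$-part of the kernel of the second determines $u$ up to an automorphism, and then $e'$. So each pair arises from $O(1)$ terms.

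It follows that $S_k(\Phi)\ll Kp+K^4p^\eps\ll Kp$. Lemma \ref{amplify} now gives
$$
\sum_{j\ge1}|c_{jj}(\Phi)|\ll p^{7/8+\eps}+p^{1+\eps}K^{-1/2}\ll p^{7/8+\eps},
$$
which proves the lemma.
\end{proof}

For $n$ not divisible by $p$, we put
$$
U_n(x,y)=\frac1{\tau(n)}\sum_{j\ge1}\lambda_j(n)\varphi_j(x)\varphi_j(y).
$$

\begin{thm}\label{near}
Let $n$ be an integer not divisible by $p$ with $p^{3/2}\le n\le p^{9/4}$. The number of pairs $(x,y)$ such that $x$ is close to $y$ and $|U_n(x,y)|>H^{-1/40}$ is $O(p^{7/8+\eta})$.
\end{thm}

\begin{proof}
An isogeny of degree less than $p$ is an integral multiple of one with cyclic kernel. So every close pair is $(x(e),y(e))$ or $(x(e),\overline{y(e)})$ for some $m\le H^{37}$ and $e\in X_m$. The value of $U_n$ at this pair is
$$
F(e)=\frac1{\tau(n)}\sum_{j\ge1}\kappa_j^\nu\lambda_j(n)\varphi_j(x(e))\varphi_j(y(e)),
$$
with $\nu=0$ or $\nu=1$, respectively. Fix $m$ and $\nu$. By \eqref{fibre}, the mean of $F$ is
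$$
F_0=\frac1{\tau(n)\psi(m)V}\sum_{d^2\mid m}\mu(d)\frac{\sqrt m}d\sum_{j\ge1}\kappa_j^\nu\lambda_j(n)\lambda_j(m/d^2).
$$
The Hecke relations express $\lambda_j(n)\lambda_j(m/d^2)$ as a sum of at most $\tau(m)$ terms $\lambda_j(a)$ with $n/m\le a\le nm$. Hence Lemma \ref{petersson} gives $F_0\ll p^{-1/50+\eps}$, and in particular $|F_0|\le\frac12H^{-1/40}$.

Let $G$ be the set of $e\in X_m$ with $|F(e)|>H^{-1/40}$. Let $g_0$ be the sign of $F$ on $G$, and $0$ elsewhere, and let $g$ be $g_0$ minus its mean. Then
$$
\langle g,F\rangle=\langle g_0,F-F_0\rangle\ge\tfrac16|G|H^{-1/40}.
$$
By Lemma \ref{variance}, the left side is $O(\psi(m)p^{7/8+\eps})$. Summing the resulting bound for $|G|$ over $m$ and $\nu$, we obtain $O(p^{7/8+\eps}H^{75})$ pairs in all.
\end{proof}

Theorems \ref{far} and \ref{near} together give the main result.

\begin{thm}\label{main}
Let $0<\eta\le1/8$ and $\delta=\eta/200000$. Let $p$ be a prime, and let $n\ge p^{2-\delta}$ be an integer not divisible by $p$. Then
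$$
\left|r(n,f_{xy})-\frac{24\,\sigma(n)}{p-1}\right|\le p^{-\delta}\,\frac{24\,\sigma(n)}{p-1}
$$
for all but $O_\eta(p^{7/8+\eta})$ pairs $(x,y)\in X\times X$. In particular, $n$ is represented by all but $O_\eta(p^{7/8+\eta})$ classes of positive definite quaternary forms of discriminant $p^2$.
\end{thm}

\begin{proof}
We may assume that $p$ is large. By \eqref{spectral}, the ratio of the error to the main term is at most $p\,n^{-1/2}\tau(n)|U_n(x,y)|$. If $n>p^{9/4}$, this is $O(p^{-1/9})$ for every pair, because $|U_n|\le3$. If $n\le p^{9/4}$, we apply Theorem \ref{far} with $a_j=\lambda_j(n)/\tau(n)$, and Theorem \ref{near}. They show that $|U_n(x,y)|\le H^{-1/40}=p^{-5\delta/2}$ for all but $O(p^{7/8+\eta})$ pairs. Outside this exceptional set, the ratio is at most $\tau(n)p^{-2\delta}\le p^{-\delta}$.
\end{proof}

\begin{cor}\label{radius}
Let $\delta=10^{-7}$, let $\ell$ and $p$ be distinct primes, and let $k$ be an integer with $\ell^k\ge p^{2-\delta}$. In the supersingular $\ell$-isogeny graph in characteristic $p$, all but $O(p^{9/10})$ vertices are joined to every vertex by a walk of length $k$. In particular, if $p$ exceeds an absolute constant, then the radius of this graph is at most $(2-\delta)\log_\ell p+1$.
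\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $\eta=1/40$ and $n=\ell^k$. Only $O(p^{9/10})$ of the $p/12+O(1)$ vertices $x$ occur in an exceptional pair. For any other $x$ and every $y\in X$, there is an isogeny $E_x\to E_y$ of degree $\ell^k$, and it is a composite of $k$ isogenies of degree $\ell$.
\end{proof}

\end{document}
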